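\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\def\cH{\mathcal H}\def\cN{\mathcal N_+}\def\cK{\mathcal K}\def\cD{\mathcal D}
\def\cS{\mathcal S}\def\cE{\mathcal E}\def\cW{\mathcal W}\def\cQ{\mathcal Q}
\def\cG{\mathcal G}\def\cC{\mathcal C}\def\cO{\mathcal O}
\def\bP{\mathbb P}\def\bQ{\mathbb Q}\def\fa{\mathfrak a}\def\fn{\mathfrak n}
\def\eps{\varepsilon}\def\om{\omega}\def\dk{\,\bar dk}\def\one{\mathbf 1}
\def\<{\langle}\def\>{\rangle}\def\Re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\begin{document}
\title{Bogoliubov's Depletion Law for Low-Energy States,\\ up to the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $N$ bosons on the unit torus with scattering length $\fa_0N^{-1+\kappa}$, we prove that the number of particles outside the condensate is asymptotic to $\frac8{3\sqrt\pi}(\fa_0N^\kappa)^{3/2}$, in all moments and with exponentially small exceptional probability. This holds on the whole spectral subspace of excitation energies $o(N^{3\kappa/2})$, for every $0<\kappa<2/3$, and uniformly up to the dilute thermodynamic limit. The energy scale $N^{3\kappa/2}$ is optimal.
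\end{abstract}

\section{Introduction}

Let $E_N$ be the ground state energy of the Hamilton operator
\[ H_N=\sum_{i=1}^N-\Delta_{x_i}+\sum_{i<j}N^{2-2\kappa}V(N^{1-\kappa}(x_i-x_j)) \]
of $N$ bosons on the three dimensional unit torus. Throughout, $V\in L^3(\mathbb R^3)$ is non-negative, radial and compactly supported, with scattering length $\fa_0>0$. After a dilation, $H_N$ describes a gas with the fixed interaction $V$ and density $N^{3\kappa-2}$. Thus $\kappa=0$ is the Gross-Pitaevskii regime, and the thermodynamic limit is reached by letting $\kappa\uparrow2/3$ with $N^{3\kappa-2}$ fixed.

Our goal is to determine the number $\cN$ of particles with non-zero momentum in states of low energy. Bogoliubov theory \cite{Bog,LHY} predicts the value
\[ \fn=\frac8{3\sqrt\pi}\,\fa_0^{3/2}N^{3\kappa/2}. \]

\begin{theorem}\label{main}
For all $\kappa_0,\eps>0$ there exist $c,C>0$ such that the following holds whenever $\kappa\ge\kappa_0$ and $N^{3\kappa-2}\le c$. We have
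\begin{gather}
\Big|E_N-4\pi\fa_0N^{1+\kappa}-\tfrac{512\sqrt\pi}{15}\fa_0^{5/2}N^{5\kappa/2}\Big|\le\eps N^{5\kappa/2},\label{m1}\\
\pm(\cN-\fn)\le\eps\fn+C(H_N-E_N).\label{m2}
\end{gather}
If $\zeta\ge0$, $\|\psi\|=1$ and $\psi=\one(H_N\le E_N+\zeta)\psi$, then, with $\lambda=cN^{-\kappa/2}$,
\begin{equation}\label{m3}
\<\psi,e^{\lambda|\cN-\fn|}\psi\>\le e^{\lambda(\eps\fn+C\zeta)}.
\end{equation}
In particular, for all $k\in\mathbb N$,
\begin{equation}\label{m4}
\<\psi,|\cN-\fn|^k\psi\>\le\big[\eps\fn+C\zeta+CkN^{\kappa/2}\big]^k.
\end{equation}
\end{theorem}

For fixed $0<\kappa<2/3$ and $\zeta=o(N^{3\kappa/2})$ it follows that $\<\cN^k\>/\fn^k\to1$ for every $k$. A relative deviation of fixed size has probability at most $e^{-cN^\kappa}$. In the thermodynamic limit, $N^\kappa$ is proportional to the surface of the box. The next proposition shows that the scales in \eqref{m3} are the right ones.

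\begin{prop}\label{opt}
For $\kappa_0>0$ there exist $c,C>0$ such that, if $\kappa\ge\kappa_0$ and $N^{3\kappa-2}\le c$:
\begin{itemize}
\item[i)] For $CN^{3\kappa/2}\le\zeta\le N$, some $\psi$ as in Theorem \ref{main} has $\<\psi,\cN\psi\>\ge c\zeta$.
\item[ii)] For $\kappa\le2/5$ and $CN^{-\kappa/2}\le\lambda\le1$, the ground state has $\<e^{\lambda\cN}\>\ge e^{c\lambda N}$.
\end{itemize}
\end{prop}
We expect ii) for $\kappa>2/5$ as well, but do not prove it.

Theorem \ref{main} improves the main theorem of Adhikari, Brennecke and Schlein \cite{ABS}. For $\kappa<1/43$, they bound $E_N-4\pi\fa_0N^{1+\kappa}$ by $CN^{43\kappa+\eps}$, estimate $\<\cN\>$ in terms of $\<(H_N-E_N)^2\>$, and show $\<\cN^k\>\le C[N^{20\kappa+\eps}\zeta^2+N^{44\kappa+2\eps}]^k$. Condensation in expectation was extended to $\kappa<2/5$ in \cite{F}, and slightly further in \cite{J}; see also \cite{BBCO,CLN}. For $\kappa=0$, condensation, the depletion and exponential moments were obtained in \cite{LS}, \cite{BBCS} and \cite{NR}, respectively. The Lee-Huang-Yang formula \eqref{m1} is well known in the thermodynamic limit \cite{YY,BCS,FS}. We derive it because we need it in finite volume, together with its case of equality.

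The closest works are the recent preprints \cite{O1,O2}, which prove condensation in the thermodynamic limit, and \cite{O3,O4}, which prove $\<\cN\>\simeq\fn$ for the ground state when the thermodynamic limit precedes the dilute limit. They also treat hard spheres, which we do not. Theorem \ref{main} concerns the distribution of $\cN$ rather than its mean, holds for excited states in an optimal energy window, and covers all scalings $0<\kappa<2/3$.

The proof is organized as follows. Sections \ref{s2}--\ref{s4} contain bounds on the scale of the healing length. There, and in Section \ref{s6}, we complete squares in the spirit of \cite{FS,NNRT,Br}. In Section \ref{s5} we state our main technical result, Prop.~\ref{tr}, which compares the creation of a particle at two distant points. In Section \ref{s6} we identify the limiting momentum distribution and obtain \eqref{m1}, \eqref{m2}. In Section \ref{s7} we deduce \eqref{m3} with exponential weights, as in \cite{NR}, but with weights depending on the momentum.

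Prop.~\ref{tr} is proved in Section \ref{s8}. Shifting the midpoints of Brownian paths along random routes, splitting the particles into groups, and bypassing bad cells are devices of \cite{O1,O2,O3,O4}, with antecedents in \cite{BPP,PS}. Ground state versions of the bounds in Section \ref{s4}, and the use of small cells to pass from densities to wave functions, also appear there. We add a path measure adapted to an arbitrary wave function, auxiliary variables that make the shifts exactly independent, and the simultaneous use of many disjoint routes, which gives the optimal dependence on the energy. No result of these preprints is assumed.

\section{The Rescaled Hamiltonian}\label{s2}

Let $A$ be a large constant depending only on $V$, fixed in Lemma \ref{dens}. We choose $L\in\mathbb N$ with $A\le\fa_0N^\kappa L^{-2}\le2A$ and dilate to $\Lambda=\mathbb R^3/L\mathbb Z^3$. Then $L^{-2}H_N$ becomes
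\[ H=\sum_i-\Delta_i+\sum_{i<j}v(x_i-x_j),\qquad\cH=H-E\ge0,\quad E=L^{-2}E_N. \]
With $\rho=N/L^3$, the scattering length $\fa$ of $v$ satisfies $A\le\fa\rho\le2A$, and
\[ L\asymp N^{\kappa/2},\qquad\rho\asymp N^{1-3\kappa/2},\qquad\fn=\tfrac8{3\sqrt\pi}(\fa\rho)^{3/2}L^3. \]
The range of $v$ and $\|v\|_1$ are $O(\fa)$. We always assume that $\rho$ and $L$ are large. Limits refer to sequences with $\rho,L\to\infty$ and $8\pi\fa\rho\to\mu$. The zero energy scattering solution $f=1-w$ and $g=vf$ satisfy
\begin{gather*}
-\Delta w=g/2,\qquad\textstyle\int g=8\pi\fa,\qquad\int(|\nabla w|^2+\frac12vf^2)=4\pi\fa,\\
0\le w\le\min(1-c,\fa/|x|),\qquad|\nabla w|\le\fa/|x|^2.
\end{gather*}

We write $a_x$ and $a_k$ for annihilation operators in position and momentum space, and set $\beta_0=\fint_\Lambda a_xdx$, $a_x^+=a_x-\beta_0$. The projection $Q$ removes the constant mode, so that $\cN=d\Gamma(Q)$. Further, $n(h)=\sum_ih(x_i)$, $p_t$ is the kernel of $e^{t\Delta}$, $\bar dk=dk/(2\pi)^3$, and $\cS_\zeta$ is the range of $\one(\cH\le\zeta)$. \emph{Cells} are the unit cubes centred at the points of $\mathbb Z^3/L\mathbb Z^3$, and $n_S$ counts the particles in a set $S$ of cells.

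The ground state energy $E(n)$ of $n$ particles is the same with and without Bose symmetry. Adding a particle in the constant mode, respectively averaging over the particle to be omitted, shows that
\begin{equation}\label{En}
E(N-m)\ge E-Cm,\qquad E(n)/n\ \text{ is non-decreasing.}
\end{equation}
We set $s(k)=|k|/\sqrt{k^2+2\mu}$ and $e(k)=\frac12\big(\sqrt{k^4+2\mu k^2}-k^2-\mu+\frac{\mu^2}{2k^2}\big)\ge0$. Then
\begin{equation}\label{ints}
\int e\dk=\frac{512\sqrt\pi}{15}\Big(\frac\mu{8\pi}\Big)^{5/2},\qquad\int\frac{s+s^{-1}-2}4\dk=\frac8{3\sqrt\pi}\Big(\frac\mu{8\pi}\Big)^{3/2}.
\end{equation}
The next bound is proved in Appendix \ref{sA}.
\begin{prop}\label{up}
We have $\limsup L^{-3}(E-4\pi\fa\rho N)\le\int e\dk$.
\end{prop}

\section{Local Renormalization}\label{s3}

Consider $n$ bosons in the unit ball $B$. Put $\chi=1-|x|^2$, $\beta=\fint_Ba_xdx$ and $n_+=n-|B|\beta^*\beta$. Let $\tilde w_x(y)$ be the projection of $w(x-y)$ onto functions with mean zero on $B$ in each variable, and $c_x=a_x-\beta+a^*(\tilde w_x)\beta^2$. With $|T|^2=T^*T$ and all integrals over $B$, define
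\begin{gather*}
H_B=\int\chi|\nabla a_x|^2+\frac12\iint\chi(x)v(x-y)|a_xa_y|^2,\\
K_B=\int\chi|\nabla c_x|^2,\qquad V_B=\frac12\iint\chi(x)v(x-y)|a_xa_y-f(x-y)\beta^2|^2.
\end{gather*}

\begin{lemma}\label{loc}
There exist $\eps_0,c>0$ such that, for $\fa$ and $\fa\varrho\ge0$ small enough,
\[ H_B-8\pi\fa\varrho\,n(\chi)+4\pi\fa\varrho^2\textstyle\int\chi\ge c\cD-1, \]
where $\cD=K_B+V_B+n_++\fa(n-\varrho|B|)^2$ if $\fa n\le\eps_0$, and $\cD=H_B+n$ otherwise.
\end{lemma}
\begin{proof}
Let $\fa n,\fa\varrho\le\eps_0$. Expanding the squares and integrating by parts gives
\begin{align*}
H_B={}&K_B+V_B+\Re\iint Wa_x^*a_y^*\beta^2-\int\chi|a(\nabla_x\tilde w_x)\beta^2|^2\\
&-\iint\chi(x)\big(|\nabla_x\tilde w|^2+\tfrac12vf^2\big)|\beta^2|^2,
\end{align*}
where $W$ is the symmetrization of $2\nabla_x\cdot(\chi\nabla_x\tilde w)+\chi(x)g(x-y)$. The two subtracted terms are at most $C\fa^2n^2n_+$ and $4\pi\fa(\int\chi)|\beta^2|^2$. By the scattering equation,
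\[ W=(\nabla\chi(x)-\nabla\chi(y))\cdot\nabla w(x-y)+O(\fa), \]
so $\|W\|_2\le C\fa$. The divergence has mean zero in both variables, so $\int Wdy=8\pi\fa\chi(x)+O(\fa^2)$. Writing $a_x=\beta+(a_x-\beta)$, we bound the operator in the lemma from below by
\[ K_B+V_B+4\pi\fa\Big(\int\chi\Big)(\beta^*\beta-\varrho)^2+16\pi\fa\Re\int\chi(a_x-\beta)^*(\beta^*\beta-\varrho)\beta-C\eps_0(n_++1). \]
By Cauchy-Schwarz, the fourth term costs half of the third and $C\eps_0(n_++1)$. Since $\int c_x=0$, the weighted Poincar\'e inequality gives $K_B\ge c\int|c_x|^2\ge\frac c2n_+-C\eps_0^2(n_++1)$. The claim follows for small $\eps_0$.

If $\fa n>\eps_0$, we split the particles into groups of size between $\eps_0/3\fa$ and $\eps_0/\fa$ and drop the interactions between groups. The first case, with $\varrho=0$, gives $H_B\ge cn$. This suffices.
\end{proof}

We rescale the lemma to the balls $B_u$ with centre $u\in\Lambda$ and a small fixed radius $\ell$, and index the operators by $u$. We may assume that the threshold $n_*=\eps_0\ell/\fa$ exceeds $3\rho|B_u|$. The translates of $\chi$ average to a constant, so integration over $u$ yields $H\ge4\pi\fa\rho N+c\int\cD_udu-CL^3$. With Prop.~\ref{up},
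\begin{equation}\label{D}
\int\cD_u\,du\le C(\cH+L^3),\qquad E\ge AN.
\end{equation}
For $\varrho=0$ the lemma gives $H_B\ge cn-C/\fa$. Using this on smaller balls we see that, for every $M$, the energy of $n$ bosons confined to $m$ cells is at least
\begin{equation}\label{conf}
Mn-C_M\rho m.
\end{equation}
If $h$ is bounded and supported in $B_u$, separating the constant mode gives
\begin{equation}\label{nh}
\Big(n(h)-n_u\fint_{B_u}h\Big)^2\le C\|h\|_\infty^2n_u(n_{+,u}+1).
\end{equation}
For a probability density $h$, this implies $(\sqrt{n(h)}-\sqrt\rho)^2\le C_h(\cD_u+1)$.

\begin{lemma}\label{kin}
Let $P\ge1$, $Y_P=P^2/(P^2+k^2)$ and $\cK_P=d\Gamma(k^2Y_P)$. Then $\cK_P\le C(\cH+L^3P)$.
\end{lemma}
\begin{proof}
Let $|y|\le\ell/4$. The kernel $\tilde w_{x+y}-\tilde w_x$ has squared Hilbert-Schmidt norm at most $C\fa^2|y|$ and operator norm at most $C\fa|y|$. Using $K_B$ if $n_u\le n_*$, and $H_B$ otherwise,
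\[ \int_{|x-u|<\ell/2}|a_{x+y}-a_x|^2dx\le Cy^2\cD_u+C|y|. \]
We integrate over $u$, average over $|y|\le\ell/4P$ and apply \eqref{D}.
\end{proof}

\section{Bounds on the Local Density}\label{s4}

\begin{lemma}\label{dens}
If $0\le h\le M$ and $|\nabla h|\le h$, and if $S$ is a set of cells, then
\[ \|e^{n(h)}e^{-\cH}\|\le e^{C_M\rho\|h\|_1},\qquad\|e^{-n_S/2}e^{-\cH}\|\le e^{-c\rho|S|}. \]
\end{lemma}
\begin{proof}
Let $S^+$ consist of the cells touching $S$. We localize each particle inside $S^+$ or outside $S$ by the IMS formula. Then \eqref{conf} and \eqref{En} give $\cH\ge M'n_S-Cn_{S^+}-C_{M'}\rho|S|$ for every $M'$. We integrate this over the level sets of the cellwise maximum of $h$. Since $h$ is comparable on neighbouring cells, we get $\cH\ge(1+M)n(h)-C_M\rho\|h\|_1$. Now
\[ \Re e^{tn(h)}\cH e^{-tn(h)}=\cH-t^2n(|\nabla h|^2), \]
and Gronwall's lemma for $\|e^{tn(h)}e^{-t\cH}\Phi\|^2$ proves the first bound.

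For the second, we add $m=\lfloor1/\fa\rfloor$ particles to each cell of $S$, in a fixed smooth orbital supported in its interior. By \eqref{En} and \eqref{D},
\[ H+C_0m|S|+C_0n(h)\ge E(N+m|S|)\ge E+Am|S|. \]
Here $0\le h\le\one_S$, $|\nabla h|^2\le Ch$, and $C_0$ depends only on $V$. We fix $A=C_0+1$. As $\cH\ge0$, we have $\cH+(\eta-C\eta^2)n(h)\ge c\rho|S|$ for a small fixed $\eta>0$. Gronwall's lemma with the weight $e^{-t\eta n(h)}$ concludes the proof.
\end{proof}

Let $u_0\ge0$ be symmetric and normalized, $u_t=e^{-t\cH}u_0$ and $3\le t\le4$. Let $W$ be Wiener measure with generator $\Delta$ and Lebesgue initial distribution. On $N$ paths $\om_i:[-2,2]\to\Lambda$ we define
\begin{equation}\label{P}
\bP(d\om)=u_{t-2}(\om(-2))\,u_{t-2}(\om(2))\,e^{4E-\sum_{i<j}\int_{-2}^2v(\om_i-\om_j)}\prod_iW(d\om_i).
\end{equation}
Its marginal at time $0$ is $u_t^2$, so its mass is at most one. Put $e_x(y)=e^{-|y-x|}$. For a path on $[-1,1]$ let $W_x=e^{|\om(-1)-x|+|\om(1)-x|}W$.

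\begin{lemma}\label{del}
Let $I$ be a set of labels, $x_i\in\Lambda$ for $i\in I$, and let $G\ge0$ depend on the paths in $[-1,1]$. Let $V_I$ be the interaction between $I$ and $I^c$ during $[-1,1]$. Then
\[ \bP(G)\le C^{|I|}\sup_{\om_{I^c}}\Big[\int Ge^{-V_I}\prod_{i\in I}W_{x_i}(d\om_i)\Big]\int u_{t-2}(X)^2\prod_{i\in I}e_{x_i}(X_i)\,dX. \]
\end{lemma}
\begin{proof}
We drop the other interactions involving $I$. On the two outer time intervals we use $p_1(X-y)\le Ce_x(X)e^{|y-x|}$. After extracting the supremum, there remains the expectation of $e^{-4(H-E)}$, for $N-|I|$ particles, in the vector $\int u_{t-2}\prod_Ie_{x_i}(X_i)dX_i$. Now apply \eqref{En} and Cauchy-Schwarz.
\end{proof}

For each cell $x$ let $G_x\ge0$ be a function of one path, with $W_x(G_x)\le C$. Expanding the product and using Lemmas \ref{del} and \ref{dens}, we find
\begin{equation}\label{prod}
\bP\prod_i\Big(1+\sum_xG_x(\om_i)\Big)\le\exp\Big(C\rho\sum_xW_x(G_x)\Big).
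\end{equation}
We call a random measure $m$ \emph{sub-Poisson with density $\varrho$} if $\bP e^{m(h)}\le e^{\varrho\|h\|_1}$ for all $0\le h\le1$. Translations and convex combinations preserve this property. By \eqref{prod}, the configuration at each time in $[-1,1]$ is sub-Poisson with density $C\rho$.

We call a cell $x$ \emph{rich} if at least $c_1\rho$ paths have $\om_i(0)$ in it and $|\om_i(\pm1)-x|\le R-1$. The paths that satisfy the first condition but not the second have small $W_x$-measure if $R$ is large. Hence \eqref{prod}, the second bound of Lemma \ref{dens} and Cauchy-Schwarz show that, for suitable fixed $c_1$ and $R$,
\begin{equation}\label{rich}
\bP(\text{no cell of $S$ is rich})\le e^{-c\rho|S|}.
\end{equation}

Finally, let $\nu_x=\nu_x^P=\sum_iP^3e^{-P|x-x_i|/4}$ be the density on the scale $1/P$.

\begin{lemma}\label{crowd}
There exists $M_0$ such that, for $P\in\mathbb N$ and $m\ge M_0\rho$,
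\begin{equation}\label{cr1}
\int\nu_x\one(\nu_x>m)dx\le C_P(\cH+L^3e^{-c_Pm}).
\end{equation}
For normalized $\Phi\in\cS_L$, the expectation of $\int\nu_x^3\one(\nu_x>M_0\rho)dx$ is at most $C_PL^3$. If $G$ is convolution with a measure of total variation at most $2$, then, for $j=1,2$ and with $C$ independent of $P$,
\begin{equation}\label{cr2}
\int(Ga)_x^*\nu_x^j(Ga)_x\,dx\le C\rho^jd\Gamma(G^*G)+C\int\nu_x^{j+1}\one(\nu_x>M_0\rho)dx.
\end{equation}
\end{lemma}
\begin{proof}
The function $\nu_x$ varies by less than a factor $2$ over distances $2/P$. We may therefore replace $x$ by points of a grid with spacing $1/P$. For a set $S$ of grid points, the sub-Poisson bound gives
\[ e^{-3\cH}e^{2c_P\sum_S\nu_x}e^{-3\cH}\le e^{Cc_P\rho|S|}. \]
With $F=\sum_x\nu_x\one(\nu_x>m/2)$ we have $e^{c_PF}\le\sum_Se^{2c_P\sum_S\nu_x-c_Pm|S|/2}$. Summing over $S$ and using operator monotonicity of the logarithm, we obtain \eqref{cr1}. For $\Phi\in\cS_L$ and $m\ge C_PL$, the case $|S|=1$ shows that the term $\cH$ can be omitted. Integration against $m\,dm$ gives the second claim.

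For \eqref{cr2} we split according to whether $\nu_x\le2M_0\rho$. On the complement we apply Cauchy-Schwarz in the measure defining $G$. This leaves averages over $y$ of $\int\nu_{x-y}\nu_x^j\one(\nu_x>M_0\rho)dx$, which are bounded by the last term of \eqref{cr2}.
\end{proof}

\section{Transport of a Particle}\label{s5}

Let $\phi$ be a smooth probability density supported in $|x|<d\le\ell$. Put $\phi_z=\phi(\cdot-z)$ and $b_z=a(\phi_z)$. We regard wave functions as functions of finite sets $X$, with the measure $dX/|X|!$. Then $(b_z^*\Phi)(X)=\sum_{s\in X}\phi_z(s)\Phi(X\setminus s)$. Let $\mathsf V_z=n(\phi_z)^{-1/2}b_z^*$. For a real normalized $\Phi$,
\[ |\mathsf V_z\Phi|^2\le G_z:=\sum_{s\in X}\phi_z(s)\Phi(X\setminus s)^2,\qquad\int G_z=1. \]
The difference $G_z-|\mathsf V_z\Phi|^2$ is the $\phi_z$-weighted sum of the squared deviations of $\Phi(X\setminus s)$ from their weighted mean. Its integral $\Delta_z$ therefore satisfies
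\begin{equation}\label{Del}
\rho\Delta_z\le\iint\phi_z(s)\phi_z(s')\|(a_s-a_{s'})\Phi\|^2+\rho\<\one(n(\phi_z)<\rho/2)\>.
\end{equation}

Let $\mathbf e_1,\mathbf e_2$ be two different coordinate vectors, $m\in\mathbb N$, and let $r\in[L/4,L/2]$ be an integer. With a fixed large integer $C_1$, we put
\[ x_j=z+10C_1m^3j\,\mathbf e_2,\qquad y_j=x_j+r\mathbf e_1,\qquad j=1,\dots,m. \]

\begin{prop}\label{tr}
Fix $\phi$ and $m$. Let $\Phi$ be real, bounded and normalized, with $D=\<\cH\>+1<\infty$. Put $\delta_N=C_{\phi,m}(D/L+\rho^{-1/10})$. There exist real functions $\alpha_{x_j},\alpha_{y_j}$ of the configuration such that, after averaging both sides over $z\in\Lambda$,
\begin{gather*}
\rho\|\mathsf V_{x_j}(1+\alpha_{x_j})\Phi-\mathsf V_{y_j}(1+\alpha_{y_j})\Phi\|^2\le C\rho\Delta_z+\delta_N,\\
\rho\|\alpha_{x_j}\Phi\|^2\le C_\phi+\delta_N,\qquad\rho\Big\|\frac1m\sum_j\alpha_{x_j}\Phi\Big\|^2\le\frac{C_\phi}m+\delta_N.
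\end{gather*}
The last two bounds also hold for $y_j$. The constant $C$ is universal.
\end{prop}

The proof is given in Section \ref{s8}. We will apply it to $\Theta=\frac1m\sum_j(b_{x_j}^*-b_{y_j}^*)\Phi$. For $0<|k|\le1$, the average of $|1-e^{irk\cdot\mathbf e_1}|^2$ over $r$ and $\mathbf e_1$ is bounded below. Hence there is $k_0=k_0(\phi,m)>0$ such that, for some $r,\mathbf e_1$ and a universal $c>0$,
\begin{equation}\label{Th}
\fint\|\Theta\|^2dz\ge cL^{-3}\sum_{0<|k|\le k_0}\<a_k^*a_k\>.
\end{equation}

\begin{cor}\label{rough}
We have $\cN\le C(L^2\cH+L^3)$.
\end{cor}
\begin{proof}
Both operators are real, so by density it suffices to consider $\Phi$ as in Prop.~\ref{tr}. Fix $\phi$ and $m=1$. We have
\[ \|(b_z^*-\sqrt\rho\,\mathsf V_z)\Phi\|^2\le2\<(\sqrt{n(\phi_z)}-\sqrt\rho)^2\>+C. \]
By \eqref{D}, \eqref{nh}, \eqref{Del} and Lemma \ref{kin}, this quantity and $\rho\Delta_z$ have averages at most $C(1+D/L^3)$. Thus $\fint\|\Theta\|^2\le C(1+D/L)$. We use \eqref{Th} for $|k|\le k_0$ and Lemma \ref{kin} for $|k|>k_0$.
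\end{proof}

\section{The Limiting Momentum Distribution}\label{s6}

\begin{prop}\label{lim}
We have $L^{-3}(E-4\pi\fa\rho N)\to\int e\dk$. If $\Phi\in\cS_\zeta$ is real and normalized and $\zeta=o(L)$, then $\<\cN\>=\fn+o(L^3)$.
\end{prop}
\begin{proof}
Expectations and squared norms are averaged over translations, and we pass to subsequences freely. By Corollary \ref{rough} and Lemma \ref{kin}, the measures $L^{-3}\sum_{k\ne0}\<a_k^*a_k\>\delta_k$ are bounded and tight. Let $\bar n$ be their weak limit.

\emph{Step 1: limiting fields.} We pass to the Fock space of excitations \cite{LNSS}, where $a_0$ is replaced by $(N-\cN)_+^{1/2}$. For real Schwartz functions $h$, periodized, let
\[ \mathsf q(h)=a^*(Qh)+a(Qh),\qquad\mathsf p(h)=i(a^*(Qh)-a(Qh)). \]
Each family commutes and has bounded second moments, so it converges in law to a stationary random field. Let $\Sigma,\Sigma'$ be the spectral measures of the two limits. The reduced states of a single mode $h$ have bounded mean occupation, hence converge in trace norm. Their limit obeys the uncertainty principle, so the densities of $\Sigma,\Sigma'$ with respect to $\bar dk$ have product at least one. By Fatou's lemma, $4\bar n+2\dk\ge\Sigma+\Sigma'$.

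Let $\xi(h)=\rho^{-1/2}(n(h)-\rho\int h)$. By \eqref{D}, \eqref{nh}, Lemma \ref{crowd} and a partition of unity, $\|\xi(h)\Phi\|$ is bounded by a Schwartz seminorm of $h$. Thus the spectral measures of $\xi$ have a tempered limit $\bar\Sigma$. In the excitation space,
\[ \xi(h)=\big[a^*(Qh)(1-\cN/N)_+^{1/2}+\text{h.c.}\big]+\rho^{-1/2}\big[d\Gamma(QhQ)-L^{-3}\cN\textstyle\int h\big]. \]
With $\mathcal M=1+d\Gamma(Q|h|Q)+L^{-3}\cN$, this gives
\[ \|(\xi(h)-\mathsf q(h))e^{it\mathsf q(h)}\mathcal M^{-1}\|\le C\rho^{-1/2}\qquad(|t|\le1). \]
Since $\<\mathcal M\>\le C$, Duhamel's formula shows that $\xi$ has the same limit in law as $\mathsf q$. Hence $\bar\Sigma\ge\Sigma$.

\emph{Step 2: the energy.} Fix $P\in\mathbb N$, $\sigma=P^{-2}$ and $\psi_x=(p_\sigma*a)_x$. From $v|a_xa_y-f\psi_x^2|^2\ge0$, the interaction is bounded below by
\[ \Re\iint g(x-y)a_x^*a_y^*\psi_x^2-\frac12\Big(\int gf\Big)\int|\psi_x^2|^2. \]
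We split $g=g_1+g_2$ with $g_1=p_{2\sigma}*g$. The contribution of $g_1$ equals
\[ \frac12\iint g_1|a_xa_y|^2+4\pi\fa\int|\psi_x^2|^2-\frac12\iint g_1|a_xa_y-\psi_x^2|^2. \]
We write $a_xa_y-\psi_x^2=a_y(a_x-\psi_x)+\psi_x(a_y-\psi_x)$ and use $|\psi_x^j|^2\le C\nu_x^j$. By Lemmas \ref{crowd} and \ref{kin}, the last integral has expectation at most $CL^3/P+o(L^3)$.

In the contribution of $g_2$ we write $a_x=\beta_0+a_x^+$. In the part with $\beta_0$ we may replace $\psi_x^2$ by $(\psi_x+\beta_0)(\psi_x-\beta_0)$, since $\int g_2=0$. Cauchy-Schwarz and the same two lemmas bound it by $CL^3P^{-1/2}+o(L^3)$. For the other part we complete the square with $d\Gamma((1-e^{-2\sigma k^2})k^2)$. With $U=\frac14g*g*\int_0^{2\sigma}p_tdt$, we have $U,\hat U\ge0$, and the sum is at least
\[ -\iint U(x-y)\psi_x^{*2}a_x^+a_y^{+*}\psi_y^2\ge-U(0)\int|\psi_x^2|^2-\iint U(x-y)|\psi_x^2a_y^+|^2. \]
As $\|U\|_1\le C\fa^2\sigma$, the last integral has expectation at most $C\sigma L^3+o(L^3)$, by Lemma \ref{crowd}. Moreover
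\[ U(0)=\tfrac12\int gw-(4\pi\fa)^2\int e^{-2\sigma k^2}k^{-2}\dk+o(\fa^2), \]
and $\int\|\psi_x^2\Phi\|^2\ge(1-o(1))\rho N$ by Jensen's inequality. Expressing $\iint g_1|a_xa_y|^2$ through $\xi$, we conclude that
\[ \liminf\frac{\<H\>-4\pi\fa\rho N}{L^3}\ge\int e^{-2\sigma k^2}\Big[k^2d\bar n+\frac\mu2d\bar\Sigma+\Big(\frac{\mu^2}{4k^2}-\frac\mu2\Big)\dk\Big]-\frac C{\sqrt P}. \]
By Step 1,
\[ k^2\bar n+\tfrac\mu2\bar\Sigma\ge\tfrac14\big((k^2+2\mu)\Sigma+k^2\Sigma'\big)-\tfrac12k^2\dk\ge\tfrac12\big(\sqrt{k^4+2\mu k^2}-k^2\big)\dk, \]
so the measure in square brackets dominates $e\dk$. We let $P\to\infty$. Prop.~\ref{up} gives the first claim and forces equality in the last display. Therefore $\bar\Sigma=\Sigma=s\dk$, we have $4\bar n+2\dk=\Sigma+\Sigma'$ away from $k=0$, and
\[ \bar n=\tfrac14(s+s^{-1}-2)\dk+\bar n(\{0\})\delta_0. \]
In particular no mass was lost in Fatou's lemma. Thus $\xi(h)^2$ is uniformly integrable, with $\lim\<\xi(h)^2\>\le\|h\|_2^2$, and $a^*(h)a(h)$ is uniformly integrable if $\int h=0$. By \eqref{ints}, it remains to exclude the atom.

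\emph{Step 3: the atom.} We apply Prop.~\ref{tr}, where now $\delta_N\to0$. By \eqref{Del}, Lemma \ref{kin} with $P=1/d$ and uniform integrability, $\limsup\rho\Delta_z\le Cd$.

Let $\one_\eta$ be the indicator that $|n(\phi_x)-\rho|\le\eta\rho$ at all $2m$ points $x\in\{x_j,y_j\}$. If $\eta\to0$ slowly enough, uniform integrability gives $(1-\one_\eta)b_x^*\Phi\to0$ at these points. Also $\|\one_{2\eta}b_x^*\|,\|\one_{2\eta}b_x\|\le2\sqrt\rho$, and $\one_\eta(\mathsf V_x-\rho^{-1/2}b_x^*)\to0$ in operator norm. We expand $\sqrt{n(\phi_x)}$ around $\sqrt\rho$ and set $\theta_x=\frac12\xi(\phi_x)-\sqrt\rho\,\alpha_x$. Then
\[ \one_\eta\Theta=\frac1{m\sqrt\rho}\sum_j\one_\eta\big(b_{x_j}^*\theta_{x_j}-b_{y_j}^*\theta_{y_j}\big)\Phi+O(\sqrt d)+o(1). \]
We take the scalar product with $\Theta$, which is bounded. We claim that $b_{x_j},b_{y_j}$ may then be replaced by $b_{x_1},b_{y_1}$.

To see this, write $\Theta=a^*(h')\Phi$ and $b_{x_j}-b_{x_1}=a(h)$, where $\int h=\int h'=0$. We have
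\[ \rho^{-1/2}a(h)\one_\eta\Theta=\rho^{-1/2}\one_{2\eta}a^*(h')a(h)\Phi+o(1). \]
The operator $\rho^{-1/2}\one_{2\eta}a^*(h')$ is bounded. By uniform integrability we may thus insert $\one(a^*(h)a(h)\le M)$ in front of $\Phi$, with an error that is small for large $M$. Splitting $h'$ into its components parallel and orthogonal to $h$, the remaining vector is $O(\rho^{-1/2})$. This proves the claim.

We obtain
\[ \limsup\|\Theta\|\le C\sqrt d+C\limsup\Big(\Big\|\frac1m\sum_j\theta_{x_j}\Phi\Big\|+\Big\|\frac1m\sum_j\theta_{y_j}\Phi\Big\|\Big)\le C\sqrt d+\frac{C_\phi}{\sqrt m}. \]
Letting $m\to\infty$ and then $d\to0$, \eqref{Th} gives $\bar n(\{0\})=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

Prop.~\ref{lim} and \eqref{ints} give \eqref{m1}. In the present units, \eqref{m2} reads
\begin{equation}\label{sharp}
\pm(\cN-\fn)\le\eps L^3+C_\eps L^2\cH.
\end{equation}
If this failed, there would be real normalized $\Phi$ violating it with constants $C_\eps\to\infty$ and $\rho,L\to\infty$. Corollary \ref{rough} then forces $\<\cH\>=o(L)$. Choose $\zeta=o(L)$ with $\<\cH\>=o(\zeta)$. The component of $\Phi$ orthogonal to $\cS_\zeta$ has norm $o(1)$ and, by Corollary \ref{rough}, contributes $o(L^3)$ to $\<\cN\>$. This contradicts Prop.~\ref{lim}.

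To prove \eqref{m3}, we conjugate $H$ with $\Gamma=(1+T)^{\otimes N}$, where $T$ is a Fourier multiplier. Let $\cQ_P=\fa\int a_x^{+*}\nu_x^Pa_x^+dx$.

\begin{lemma}\label{conj}
Let $1\le P\le\rho$ and $0\le\lambda\le1/4$. Put $\mathcal R=L^3P$ if $T=\pm\lambda Y_PQ$, and $\mathcal R=N$ if $T=\lambda(1-Y_P)$. Then
\[ \Re\Gamma H\Gamma^{-1}\ge H-C\lambda^2(\cH+\cN+\cQ_1+\cQ_P+\mathcal R). \]
\end{lemma}
\begin{proof}
Let $T=\pm\lambda Y_PQ$ and write $(1+T)^{\pm1}=1+T'\pm T''$. On two particles, set
\[ T_e=T_1'+T_2'+T_1'T_2'+T_1''T_2'',\qquad T_o=T_1''+T_2''+T_1''T_2'+T_1'T_2''. \]
The real part of the conjugated potential is
\begin{equation}\label{cv}
(1+T_e)v(1+T_e)-T_ovT_o\ge v+2\Re T_ev-T_ovT_o.
\end{equation}
Both $T'/\lambda^2$ and $T''/\lambda$ are $Q$ followed by convolution with a kernel $|h|\le CP^2e^{-P|x|/2}/|x|$. Such kernels satisfy $|h*\varphi|^2\le CP^3e^{-P|\cdot|/2}*|\varphi|^2$. Hence the sums over pairs of $T_ovT_o/\lambda^2$ and of $T_evT_e/\lambda^4$ are at most $C(\cQ_P+\cN)$.

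For the term $T_ev$ we use
\begin{equation}\label{Vren}
\iint v|a_xa_y-f\beta_0^2|^2\le C(\cH+L^3+\cN+\cQ_1).
\end{equation}
To prove this, let $|x-u|<\ell/2$ and decompose $(a_xa_y-f\beta_0^2)\Phi$ according to whether $n_u\le n_*-2$. On that part we compare with $V_B$, and note that $\fa\int|\beta_u^2-\beta_0^2|^2du\le C(\cQ_1+\cN)$. On the other part we use $H_B$ and $\fa\rho^2\one(n_u>n_*-2)\le C\cD_u$. Then \eqref{D} gives \eqref{Vren}.

By Cauchy-Schwarz and \eqref{Vren}, we may replace $a_xa_y$ by $f\beta_0^2$ on the right of $T_ev$. There remains $\sum_{k\ne0}\hat g(k)T_e(k,-k)\<a_ka_{-k}\Phi,\beta_0^2\Phi\>$, which is bounded by
\[ C\lambda^2\sum_{k\ne0}Y_P(k)\|a_k\Phi\|(\|a_{-k}\Phi\|+\|\Phi\|)\le C\lambda^2\<\cN+\cK_P+L^3P\>. \]
Lemma \ref{kin} completes the first case.

In the second case, $1+T$ is a multiple of $1-\frac\lambda{1+\lambda}Y_P$. We apply \eqref{cv} to this operator, and Cauchy-Schwarz directly to $T_ev$. The error is at most $C\lambda^2(H+\fa\int a_x^*\nu_x^Pa_x)\le C\lambda^2(\cH+\cQ_P+N)$.
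\end{proof}

From now on $\zeta$ is measured in the units of $H$, and $\lambda\le c/L$. We may assume $\zeta\le\rho L$, since otherwise $L^2\zeta\ge N$. Let $\mathsf M(T)$ be the maximum of $\|\Gamma\Psi\|^2$ over unit vectors in the finite dimensional space $\cS_\zeta$. For a maximizer $\Psi$, let $\<\cdot\>$ refer to $\Phi=\Gamma\Psi/\|\Gamma\Psi\|$. Since $\cH\Psi\in\cS_\zeta$, we have $\<\Gamma^2\Psi,\cH\Psi\>=\mathsf M\<\Psi,\cH\Psi\>$. Thus
\begin{equation}\label{ag}
\<\Re\Gamma\cH\Gamma^{-1}\>\le\zeta,\qquad\partial\log\mathsf M=2\<d\Gamma((1+T)^{-1}\partial T)\>.
\end{equation}
The second identity holds almost everywhere along a smooth family of multipliers.

We need two bounds on $\cQ_P$. First, $\|e^{n(h)}\Gamma e^{-n(h)}\|\le e^{3\lambda N}$ for $0\le h\le1$. Lemma \ref{dens} therefore gives $\|\one(\nu_x^1>C\rho L^2)\Phi\|\le e^{-\rho L^2}$ for large $C$. We use \eqref{cr2}, integrate \eqref{cr1} over $m\le C\rho L^2$, and apply Corollary \ref{rough}. This yields
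\begin{equation}\label{Q1}
\<\cQ_P\>\le P^3\<\cQ_1\>\le CP^3(L^2\<\cH\>+L^3).
\end{equation}
Second, $QP^3e^{-P|\cdot-y|/4}Q\le CPk^2Y_P$, by Sobolev's inequality for $|k|\le P$ and the supremum bound for $|k|>P$. Separating the condensate in $\nu_x^P$, we get
\begin{equation}\label{Q2}
\cQ_P\le C\cN+C\fa P\cN\cK_P.
\end{equation}

Fix $P_0=1/\eps$, and then $c$ small. For $T=\pm\lambda Y_{P_0}Q$, Lemma \ref{conj}, \eqref{ag} and \eqref{Q1} give $\<\cH\>\le2\zeta+C_\eps c^2L$. By \eqref{sharp} and Lemma \ref{kin}, $\<d\Gamma(Y_{P_0}Q)\>$ then differs from $\fn$ by at most $\mathfrak e=C\eps L^3+C_\eps L^2\zeta$. Integrating \eqref{ag} in $\lambda$,
\begin{equation}\label{M0}
\log\mathsf M(\pm\lambda Y_{P_0}Q)\le2\lambda(\pm\fn+\mathfrak e).
\end{equation}
With the lower sign we have $(1-\lambda)^{2\cN}\le\Gamma^2$. This controls the lower tail of $\cN$.

For the upper tail, suppose that all unit vectors in $\cS_\zeta$ satisfy
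\begin{equation}\label{ind}
\<\Psi,e^{\lambda_1\cN}\Psi\>\le e^{\lambda_1n}
\end{equation}
for some $\lambda_1=c'/L$ and $n\ge\fn$. This is trivial for $n=N$. Let $\lambda\le\lambda_1/4$ and $P_*=\max(P_0,\rho L^2/n)$. For $0\le T\le\lambda Q$, \eqref{ind} gives $\|\one(\cN>4n)\Phi\|^2\le e^{-\lambda_1n}$. This is smaller than any power of $N$, because $\kappa\ge\kappa_0$. Hence \eqref{Q2} and Lemma \ref{kin} give $\<\cQ_P\>\le CL^2(\<\cH\>+L^3P)$ for $P\le\rho L^2/n$. For $P=P_0$ we have \eqref{Q1}. By Lemmas \ref{conj} and \ref{kin} we conclude, for $P_0\le P\le P_*$, that
\[ \<\cK_P\>\le\begin{cases}C(\zeta+L^3P)&\text{if }T=\lambda Y_PQ,\\C(\zeta+L^3P+\rho L)&\text{if }T=\lambda(1-Y_P).\end{cases} \]
In the first case we integrate \eqref{ag} from $P_0$ to $P_*$, using $d\Gamma(\partial_PY_P)\le2P^{-3}\cK_P$ and \eqref{M0}. In the second we integrate in $\lambda$ at $P=P_*$, using $d\Gamma(1-Y_P)=P^{-2}\cK_P$. Since $1+\lambda Q\le(1+\lambda Y_PQ)(1+\lambda(1-Y_P))$, Cauchy-Schwarz gives
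\[ \log\<\Psi,(1+\lambda)^{\cN}\Psi\>\le\lambda(\fn+C\mathfrak e+Cn/L). \]
So \eqref{ind} holds with $n$ replaced by $\fn+C\mathfrak e+Cn/L$, and with a smaller $c'$. After a number of steps depending only on $\kappa_0$, it holds with $n=\fn+C\mathfrak e$. We combine this with the lower tail, rename $\eps$ and return to the original units. This proves \eqref{m3}. Finally, \eqref{m3} implies $\<\psi,(|\cN-\fn|-\eps\fn-C\zeta)_+^k\psi\>\le k!\lambda^{-k}$, which gives \eqref{m4}.\qed

\begin{proof}[Proof of Proposition \ref{opt}]
Let $\Psi$ be the ground state, $h=\cos(2\pi x\cdot\mathbf e_1/L)$ and $\Psi_t=e^{itn(h)}\Psi$, with $0<t\le1$. We have $Q+e^{ith}Qe^{-ith}\ge ct^2$. For $\lambda\le1$ this implies $\|e^{-\lambda Q}e^{ith}e^{-\lambda Q}\|\le e^{-c\lambda t^2}$, and so
\begin{equation}\label{tw}
\|e^{-\lambda\cN}\Psi_t\|\le e^{-c\lambda t^2N}\|e^{\lambda\cN}\Psi\|.
\end{equation}
If $t^2N\ge CL^3$, then \eqref{m3} and \eqref{tw} give $\|\one(\cN\le ct^2N/2)\Psi_t\|\le1/4$. On the other hand $L^2\<\Psi_t,\cH\Psi_t\>\le4\pi^2t^2N$. Projecting $\Psi_t$ onto $L^2\cH\le64\pi^2t^2N$ proves i).

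For ii), let $G(z)=\<\Psi,e^{zn(h)}\Psi\>$. The function $n(h)$ is a bounded multiple of $\int h(u)(n_u-\rho|B_u|)du$. By \eqref{D}, every state thus has $\<n(h)\>^2\le CN\<\cH+L^3\>$. For real $|z|\le2$, the normalized vector $e^{zn(h)/2}\Psi$ has $\<\cH\>\le CN/L^2$. Moreover $L^3\le CN/L^2$ if $\kappa\le2/5$. Integrating $(\log G)'$, we obtain $\log|G|\le CN/L$ on the disc $|z|\le2$. If $\|e^{\lambda\cN}\Psi\|\le e^{c'\lambda N}$ with $c'$ small, then \eqref{tw} gives $\log|G|\le-c\lambda N$ on $[i/2,i]$. As $G(0)=1$, the two constants theorem forces $\lambda\le C/L$.
\end{proof}

\section{Analysis of the Transport}\label{s8}

In this section we prove Prop.~\ref{tr}. Constants may depend on $\phi$, except in the last step. Dependence on $m$ is indicated.

\subsection{Choice of the Path Measure}

Let $u_0=(\Phi^2+L^{-3N})^{1/2}/\sqrt2$ and $\gamma(t)=\int\Phi^2\log(u_t/|\Phi|)$. Then $\gamma(0)\ge-1$, and $\gamma\le0$ by Jensen's inequality. Testing the equation for $u_t$ with $\Phi^2/u_t$ gives
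\[ 0\le\int u_t^2|\nabla(\Phi/u_t)|^2=\<\cH\>+\gamma'(t). \]
Hence we can choose $t\in[3,4]$ such that $F=\Phi/u_t$ satisfies $\int u_t^2|\nabla F|^2\le4D$ and $\int\Phi^2\log F^2\le8D$. We use this $t$ in \eqref{P} and set $\bQ=F(\om(0))^2\bP$. Under $\bQ$, the configuration $X=\om(0)$ has law $\Phi^2$. By the entropy inequality,
\begin{equation}\label{ent}
\bP|\nabla F|^2\le4D,\qquad\bQ(G)\le8D+\log\bP(e^G).
\end{equation}

\subsection{Auxiliary Variables}

For measures $m_t,m_t'$ on $\Lambda$ depending on $t\in[-1,1]$, let
\[ B(m,m')=\int_{-1}^1dt\iint v(x-y)m_t(dx)m_t'(dy). \]
Paths are identified with moving point masses. Let $\hat p_t=p_t+|\nabla p_t|*(|\cdot|^{-2}\one_{|\cdot|\le3})$. Then
\begin{equation}\label{ph}
\hat p_t(y)\le Ct^{-1/2}(t+y^2)^{-1}e^{-2|y|}\qquad(0<t\le1).
\end{equation}
For a point $s$ and a label $i$ we define
\[ m_t^s=p_{|t|}(\cdot-s),\qquad\hat m_t^s=\hat p_{|t|}(\cdot-s),\qquad m_t^i=p_{1-|t|}(\cdot-\om_i(\operatorname{sgn}t)). \]
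Let $W_i^s$ be the unnormalized bridge measure with endpoints $\om_i(\pm1)$ and midpoint $s$. For a set $\om'$ of paths, let $Z_i(s;\om')=\int e^{-B(\om,\om')}W_i^s(d\om)\le1$. Suppose $|s-\om_i(\pm1)|\le R+2$. Then $W_i^s$ has mass at least $c$ and marginals at most $C(m^s+m^i)$. By Jensen's inequality,
\begin{equation}\label{Z}
Z_i(s;\om')\ge c\exp(-CB(m^s+m^i,\om')).
\end{equation}

Let $s,s'$ lie in the union $\Omega$ of two adjacent cells, within distance $R+2$ of the endpoints. We join them by two segments through a uniformly chosen point of $\Omega$. The supremum of $B(m^z,\om')$ along a segment is at most its initial value plus the integral of its gradient. Its mean is therefore at most $CB(\hat m^s+\hat m^{s'},\om')$. We integrate $\nabla\varphi$ along the segments and use \eqref{Z} and Jensen's inequality. For a fixed $C_2\ge1$, this gives
\begin{multline}\label{Poi}
e^{-C_2B(\hat m^s+\hat m^{s'}+m^i,\om')}|\varphi(s)-\varphi(s')|^2\\
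\le C\int_\Omega Z_i(z;\om')|\nabla\varphi(z)|^2\big(|z-s|^{-2}+|z-s'|^{-2}\big)dz.
\end{multline}

Given the paths, we now sample further variables. We keep the names $\bP,\bQ$ for the extended measures; \eqref{ent} remains valid. The parameters are integers $q$ and $q'>6q$, large numbers $M,\lambda_0$, and a small $\tau$. We put $K=\lfloor\tau\rho\rfloor$, and $\theta=ce^{-2CM}$ with the constants of \eqref{Z}.

\emph{Colours.} Each particle independently receives each of $K$ mutually exclusive colours with probability $\lambda_0/(\theta\rho)$. Let $\om^\circ$ be the uncoloured paths, and $Z_i(s)=Z_i(s;\om^\circ)$. Let $\mu_i^s$ be the probability measure proportional to $e^{-B(\om,\om^\circ)}W_i^s$.

\emph{Edges.} A coloured particle $i$ chooses uniformly one of the six lattice edges at the cell containing $\om_i(0)$. If both $\om_i(\pm1)$ are within distance $R$ of the centre of this edge, it joins the edge with probability $\min(1,\theta/Z_i(\om_i(0)))$. If at least $q$ particles of one colour join an edge, the $q$ with lowest labels are called \emph{mobile}. A \emph{unit} is a pair of a colour and a cell. Its labels are the mobile labels of this colour on the six edges. It is \emph{complete} if it has $6q$ labels.

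\emph{Slots.} Each unit has $q'$ slots. The mobile particles of its colour that lie in its cell at time $0$ occupy distinct, uniformly chosen slots. The \emph{site} of an occupied slot is the position of its particle. Empty slots receive independent uniform sites in the cell. A complete unit is \emph{regular} if $B(\hat m^s,\om^\circ)\le M$ and $B(m^i,\om^\circ)\le M$ for all its sites $s$ and labels $i$. In this case $Z_i(s)\ge\theta$.

\emph{Candidates.} In a regular unit, each pair $\sigma$ of a label $i$ and a slot with site $s$ receives a candidate path $\om_\sigma$. It is the actual path if $i$ occupies the slot, and an independent sample of $\mu_i^s$ otherwise. We put
\[ m_\sigma=\om_\sigma+m^s+m^i,\qquad\hat m_\sigma=\om_\sigma+\hat m^s+m^i. \]
Coloured paths that are not candidates are called \emph{idle}. For these, $m_\sigma=\hat m_\sigma$ is the path itself. Let $\mathfrak m=\sum_\sigma m_\sigma$, summed over all candidates and idle paths.

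\emph{Closed pairs.} A \emph{partner} of a candidate $\sigma$ is a candidate or an idle path $\sigma'$ that shares neither its label nor its slot. Let
\[ J(\sigma,\sigma')=C_2\big[B(\hat m_\sigma,m_{\sigma'})+B(m_\sigma,\hat m_{\sigma'})\big]. \]
Each such pair is independently declared \emph{open}. The probability is $e^{-J+B(\om_\sigma,\om_{\sigma'})}$ if both paths are actual, and $e^{-J}$ otherwise. The other pairs are \emph{closed}. This is a variant of the Edwards-Sokal coupling \cite{ES}. A regular unit is \emph{good} if none of its candidates is in a closed pair.

Below we fix disjoint sets of cells, called tubes. A mobile label is \emph{free} if the two units on its edge are good and lie in the same tube. Its \emph{side} is the one of these units in which it sits. The \emph{environment} $\cE$ consists of all data except the assignment of the free labels to slots. The \emph{state} of a colour in a tube consists of the sides of its free labels and the set of slots that they occupy. The environment and the states determine $X$ as a set.

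\begin{lemma}\label{indep}
Under $\bP(\cdot|\cE)$ the sides are independent fair coins. Given the sides, the free labels of each unit occupy a uniformly chosen set of available slots, independently for different units.

Let $\mathcal J_i$ be the conditional expectation, given $\cE$, of the squared change of $F$ when the free label $i$ jumps to a uniformly chosen empty slot on its other side. Then $\bP\sum_i\mathcal J_i\le CD$.
\end{lemma}
\begin{proof}
Consider a mobile particle in a regular unit. Its Wiener measure, its interaction with $\om^\circ$ and the probability of joining its edge combine to $\frac\theta6ds\,\mu_i^s(d\om)$. Empty slots contribute $ds$, and the other candidates contribute $\mu_i^s$. The product does not depend on the assignment. An open pair has total weight $e^{-J}$, whether or not its paths are actual. Closed pairs involve no free label. Finally, if $n$ slots of a unit are occupied, $n'$ of them by labels that are not free, each assignment has probability $(q'-n)!/q'!$. The free labels can be placed in $(q'-n')!/(q'-n)!$ ways, and the product is independent of $n$. This proves the first claim.

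Suppose $i$ jumps from the site $s$ to the site $s'$. Given the paths, $s'$ was sampled uniformly. Regularity and the rule for open pairs show that both units are good with probability at most $C\exp(-C_2B(\hat m^s+\hat m^{s'}+m^i,\om'))$, where $\om'$ consists of all actual paths but $\om_i$. Given $\om'$ and $\om_i(\pm1)$, the weight of $s$ under $\bP$ is $Z_i(s;\om')ds\le ds$. Thus \eqref{Poi} gives $\bP\mathcal J_i\le C\bP|\nabla_iF|^2$, and we apply \eqref{ent}.
\end{proof}

The coloured particles at a given time, and the sites, form sub-Poisson measures with density $C\tau\rho$, up to a constant factor. The same holds for the sums of the $m^s$ and of the $m^i$, which are convolutions of these. The sampled candidates are conditionally independent, with means at most $C\theta^{-1}(m^s+m^i)$. By H\"older's inequality,
\begin{equation}\label{mP}
c\,\mathfrak m_t\text{ is sub-Poisson with density }C\tau\rho,
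\end{equation}
where $c,C$ do not depend on $\tau$.

\begin{lemma}\label{adm}
Let $\mathcal I$ be the set of $z\in\Lambda$ with $B(\hat m^z,\om^\circ)>M$ or $B(\hat m^z,\mathfrak m)>M'$. If $M$ and then $M'$ are large enough, $\bQ|\mathcal I|\le C(D/\rho+L^3\rho^{-11/10})$.
\end{lemma}
\begin{proof}
By \eqref{ph}, $\hat p_t(y)\le Ct^{-1/2}\sum_{\sqrt t\le l\le1}l^{-2}e^{-|y|/l}$, summed over dyadic $l$. Each of the two functions of $z$ is therefore at most $C\fa\sum_ll^{-1}m^{(l)}(b_l(z))$. Here $b_l(z)$ is the dyadic cube of side $l$ containing $z$, and $m^{(l)}$ is sub-Poisson with a density $\varrho\asymp\rho$. For $\om^\circ$ the constants do not depend on $M$.

Let $N_l$ count the cubes with $m^{(l)}(b)>4\varrho l^{7/6}$. Outside these cubes the function is bounded by a constant, so it suffices to estimate $\sum_ll^3N_l$. For $l>\varrho^{-3/5}$, summation over sets of cubes gives
\[ \log\bP\exp(\varrho l^{7/6}N_l)\le L^3l^{-3}e^{-\varrho^{3/10}}, \]
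and we use \eqref{ent}. For $l\le\varrho^{-3/5}$ we use $l^3N_l\le l^{11/6}m^{(l)}(\Lambda)/\varrho$ and $\bQ\,m^{(l)}(\Lambda)\le8D+\varrho L^3$.
\end{proof}

\subsection{Defective Units}

Let $J_u$ be the sum of $J(\sigma,\sigma')$ over the candidates $\sigma$ of a unit $u$ and their partners. We call a unit with cell $x$ \emph{defective} unless it is good, $J_u\le1$, and one of its sites has $\phi_x(s)\ge1$.

\begin{lemma}\label{pei}
Given $q$ and $\delta>0$, the other parameters can be chosen such that, for every set $S$ of units, $\bP(\text{all units of $S$ are defective})\le\delta^{|S|}$.
\end{lemma}
\begin{proof}
We distinguish five types of defects. One type must occur on a fifth of $S$, so it suffices to prove the bound for each type, with arbitrarily small $\delta$. We choose $q',\lambda_0,M,\tau$ in this order.

1) No site has $\phi_x(s)\ge1$. At least $q'-6q$ sites of each unit are independent and uniform, so large $q'$ suffices.

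2) The cell is not rich. As $S$ involves at least $|S|/K$ cells, \eqref{rich} gives the bound $e^{-c|S|/\tau}$.

3) The cell is rich and the unit is incomplete. Given the paths, each of $c_1\rho$ particles joins a prescribed edge with a prescribed colour with probability at least $\lambda_0/6\rho$. As $Z_i\le1$, this lower bound can be realized by independent choices. The exponential Markov inequality gives the bound $(6e^{q-c\lambda_0})^{|S|}$.

4) The cell is \emph{crowded}. With $\|m\|_x=\int_{-1}^1|t|^{-1/2}m_t(e_x)dt$, this means that $\|\om^\circ\|_x>C\rho$, with $C$ large, or that $\|\mathfrak m\|_x>\sqrt\tau\rho$. The sub-Poisson bounds, including \eqref{mP}, give $e^{-c|S|/\sqrt\tau}$.

5) The unit is complete and not crowded, but it is irregular, or the sum of $J+\one(\text{closed})$ over its pairs is at least $1$. The neighbourhood of a unit consists of itself and its six neighbours of the same colour. We thin $S$ by a factor $125$ so that the neighbourhoods are disjoint, and then keep each unit with probability $1/4$. By Markov's inequality, there is $S'\subset S$ with $|S'|\ge|S|/1000$ with the following property. Each $u\in S'$ is irregular, or its sum is at least $1/2$ after omitting the partners in the other neighbourhoods of $S'$. There are at most $2^{|S|}$ choices of $S'$.

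We sum over the set $I$ of the $6q|S'|$ labels of $S'$, with their edges, and apply Lemma \ref{del}. Their colours contribute $(\lambda_0/\theta\rho)^{|I|}$. Since $6qK\le\rho$, Lemma \ref{dens} and $n(e_x)\le\rho e^{n(e_x)/\rho}$ bound the sum over $I$ of the last factor in Lemma \ref{del} by $(C\rho)^{|I|}$. Including the probability of joining its edge, the measure of each path in $I$ is at most $C\theta$ times a probability measure. Under this measure the endpoints are uniform in a ball, the midpoint $s$ is independent and uniform in two cells, and the path has law $\mu_i^s$.

Fix the other paths, their colours and edges, and all variables of the units outside the neighbourhoods. The events for different $u\in S'$ are then independent. Let $x$ be the cell of $u$. The means of $B(\hat m^s,\om^\circ)$ and $B(m^i,\om^\circ)$ are at most $C\fa\|\om^\circ\|_x\le C$. So $u$ is irregular with probability at most $C/M$. Given the assignment, each candidate $\sigma$ of $u$ is independent of each of its partners. On the regular event, $m_\sigma$ and $|t|^{1/2}\hat m_\sigma$ have means at most $C_\theta e_x$. Hence the mean of $J(\sigma,\sigma')$ is at most $C_\theta\fa\|m_{\sigma'}\|_x$. The fixed partners have total norm at most $\sqrt\tau\rho$, since otherwise the cell is crowded. The number of the other partners is bounded. Altogether, the probability is at most
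\[ \big[(C\lambda_0)^{6q}\big(C/M+C_\theta(\sqrt\tau+\fa)\big)\big]^{|S'|}.\qedhere \]
\end{proof}

\subsection{Routes}

We use unpredictable paths, as in \cite{BPP}. For $2^{3l/4}\le\sqrt L$, let $Y_l$ be the linear interpolation of independent uniform points of $[-1,1]^2$ at the times $2^l,2\cdot2^l,\dots$, with $Y_l(0)=0$. Let $Y=\sum_{l\ge0}2^{3l/4}Y_l$. This function has bounded slope, and $|Y(k)|\le C\min(k^{3/4},\sqrt L)$. With $k'=\min(k,r-k)_+$, put
\[ w(k)=C_1\min\big((m^4+k')^{3/4},\sqrt L\big). \]
The $j$-th \emph{route} $\gamma$ joins $x_j$ to $y_j$. It runs along shortest lattice paths through the integer parts of $z+k\mathbf e_1+10jw(k)\mathbf e_2+Y(k')$, $0\le k\le r$, where $Y$ is orthogonal to $\mathbf e_1$. Its steps are bounded independently of $m$. The $j$-th \emph{tube} consists of the cells within transverse distance $4w(k)$ of $z+k\mathbf e_1+10jw(k)\mathbf e_2$, for $-m^4-C_1\le k\le r+m^4+C_1$. The $m$ tubes are disjoint, and we call them a \emph{bundle}. The torus contains $\asymp L/m$ disjoint lattice translates of the bundle, and we fix such a family.

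For two independent routes in one tube, let $\cO=\sum_{x\in\gamma,x'\in\gamma'}e^{-|x-x'|}$. Given the variables that determine $Y$ up to time $k$, the density of $Y(k+n)$ is at most $C(n^{-3/2}+1/L)$. Indeed, $Y(k+n)$ contains a fresh variable of weight at least $2^{3l/4}/2$ whenever $2^{l+1}\le n$. This bound is summable over $n\le L$. Ordering the times in the moments of $\cO$, we obtain a universal $0<\epsilon<1/27$ with
\begin{equation}\label{eit}
\mathsf E\,e^{2\epsilon\cO}\le C.
\end{equation}
We fix $q=\lceil3/\epsilon\rceil$.

\begin{lemma}\label{route}
On the subsets $\mathcal X$ of a tube there is a function $\cG(\mathcal X)=\sum_{\emptyset\ne S\subset\mathcal X}c_S$, with $c_S\ge0$ and $\sum_Sc_S\delta^{|S|}\le C\delta$ for small $\delta$, such that $\cG(\mathcal X)<1$ implies the following. The set $\mathcal X$ avoids the two ends and their neighbours. There is a random self-avoiding path $\tilde\gamma$ between the ends, inside the tube and avoiding $\mathcal X$, with $\mathsf Ee^{\epsilon|\tilde\gamma\cap\tilde\gamma'|}\le C$.
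\end{lemma}
\begin{proof}
Connectedness is measured in the supremum norm. Let $\cG_1$ count the $1$-connected $\cC\subset\mathcal X$ with $|\cC|\ge c\min(\operatorname{dist}(\cC,\{x_j,y_j\})^{3/4},\sqrt L)$, for a small $c$. It has the required bound, since at most $C^n$ connected sets of size $n$ contain a given cell.

If $\cG_1=0$, the components of $\mathcal X$ met by $\gamma$ stay away from the boundary of the tube and do not surround its ends. By a theorem of Kesten (see \cite{T}), the exterior boundary of a finite $1$-connected subset of $\mathbb Z^3$ is connected by nearest neighbour steps. This boundary consists of the cells at distance one that are joined to infinity off the set. We follow $\gamma$ until it meets a component, walk along the exterior boundary to the cell following its last visit, and continue. Erasing loops gives $\tilde\gamma$.

We have $|\tilde\gamma\cap\tilde\gamma'|\le\cO+27\sum|\cC|$, summed over the $2$-connected components within distance one of both $\gamma$ and $\gamma'$. Hence $\mathsf Ee^{\epsilon|\tilde\gamma\cap\tilde\gamma'|}\le C+\cG_2$, with
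\[ \cG_2=\mathsf E\,e^{\epsilon\cO}\sum_{\mathcal F}\prod_{\cC\in\mathcal F}e^{|\cC|}\one(\cC\subset\mathcal X). \]
Here $\mathcal F$ runs over the non-empty families of disjoint $2$-connected sets within distance one of both routes. If the indicators are replaced by $\delta^{|\cC|}$, the sum is at most $e^{C\delta\cO}-1$. By \eqref{eit} we can take $\cG=\cG_1+\cG_2$.
\end{proof}

A colour is \emph{passable} in a tube if $\cG<1$ for its set of units that are not good. A tube \emph{fails} if, for more than $K/2$ colours, $\cG\ge1$ for the set of defective units. Different colours and tubes involve disjoint sets of units. By Lemma \ref{pei}, $n$ given tubes therefore all fail with probability at most $(2^K(C\delta)^{K/2})^n\le e^{-2Kn}$, where we have now fixed $\delta$. By \eqref{ent},
\begin{equation}\label{fail}
\bQ(\text{number of failing tubes})\le C(D+Le^{-K})/K.
\end{equation}

\begin{lemma}\label{coup}
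Fix $\cE$, a tube and a passable colour, and let $\nu$ be the law of its state. Let $o,o'$ be slots of its two end units. There is a probability measure $\pi$ on pairs of states, with marginals at most $C\nu$, such that the second set of occupied slots is obtained from the first by vacating $o$ and filling $o'$. The measure $\pi$ does not depend on the sites or the candidates. After averaging over the other states,
\[ \pi|F(X)-F(X')|^2\le C\sum\mathcal J_i, \]
summed over the free labels of this colour and tube.
\end{lemma}
\begin{proof}
We sample $\tilde\gamma$ and choose uniformly one label on each of its edges. This gives a chain $\Gamma=(i_1,\dots,i_n)$. For two independent chains,
\[ \mathsf E4^{|\Gamma\cap\Gamma'|}\le\mathsf E(1+3/q)^{|\tilde\gamma\cap\tilde\gamma'|}\le C. \]
We sample the initial state from $\nu$, conditioned on all $i_k$ being at the initial vertex of their edge. In the first unit we choose uniformly an occupied slot $o_0$, and in each later unit an empty slot $o_k$. In the $k$-th state, $i_1,\dots,i_k$ have changed sides, $o_0$ is vacated and $o_k$ is filled. Let $\mathbf s_k$ be its configuration of sides. Given $\Gamma$ and $\mathbf s_0$, the passage from state $k-1$ to state $k$ has the law of a jump of $i_k$ from $\mathbf s_{k-1}$.

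The densities of the first and last states with respect to $\nu$ depend only on the sides, and have second moments at most $\mathsf E2^{|\Gamma\cap\Gamma'|}$. Let $Z(\mathbf s,i)\nu(\mathbf s)$ be the probability that $(\mathbf s_{k-1},i_k)=(\mathbf s,i)$ for some $k$. Then
\[ \mathsf E\sum_kZ(\mathbf s_{k-1},i_k)=\sum_i\nu\big(Z(\cdot,i)^2\big)\le\mathsf E\,|\Gamma\cap\Gamma'|\,2^{|\Gamma\cap\Gamma'|}\le C. \]
With probability at least $1/2$, this sum and the two densities are thus bounded by a constant. We condition on this event and on $(o_0,o_n)=(o,o')$, which has conditional probability $q'^{-2}$. This defines $\pi$. By Cauchy-Schwarz, the values $F_k$ of $F$ in the successive states satisfy
\[ |F_n-F_0|^2\le C\sum_k|F_k-F_{k-1}|^2/Z(\mathbf s_{k-1},i_k). \]
The unconditioned expectation of the last sum is at most $\sum_i\mathcal J_i$.
\end{proof}

\subsection{Proof of Proposition \ref{tr}}

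We fix a tube with ends $x,y$. Estimates are averaged over the tubes of the family and over the translations of the family. A quantity is \emph{negligible} if its average is at most $\delta_N/\rho$. We use the squared Hellinger distance $\mathsf h(\mu,\nu)=\int(\sqrt{d\mu}-\sqrt{d\nu})^2$. It is bounded by the total variation, decreases under maps, and satisfies $\mu(S)\le2\nu(S)+2\mathsf h(\mu,\nu)$.

\emph{Step 1: weights.} Let $\iota$ run over the triples of a passable colour and slots $o,o'$ as in Lemma \ref{coup}. Let $s,s'$ be the two sites. Let $\cE_\iota$ be the environment without these sites and their candidates, and $J_\iota$ the sum of $J$ over the pairs involving these candidates. Given $\cE_\iota$ and the states, the omitted variables have weight
\[ \one\big(B(\hat m^s,\om^\circ),B(\hat m^{s'},\om^\circ)\le M\big)\,e^{-J_\iota}\,ds\,ds'\,\mu^{s,s'}, \]
where $\mu^{s,s'}$ is the product of the laws of the candidates. Let $Z_\iota=\mu^{s,s'}(e^{-J_\iota})$.

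Let $\Xi(z)$ be $B(\hat m^z,\mathfrak m)$ without the two slots. Let $\Xi_0$ be the sum of $B(m^i,\hat m_{\sigma'})$ over the candidates of the two slots, with labels $i$, and over their partners $\sigma'$ outside the two slots. By Jensen's inequality,
\[ Z_\iota\ge\exp\big(-C(1+\Xi_0+\Xi(s)+\Xi(s'))\big). \]
With $\vartheta(t)=\min(1,(2-t)_+)$ and $M'\ge1$, we define
\[ w_\iota=\phi_x(s)\phi_y(s')\,\vartheta(\Xi_0/2)\,\vartheta(\Xi(s)/M')\,\vartheta(\Xi(s')/M')/Z_\iota,\qquad\cW=\sum_\iota w_\iota. \]
Then $w_\iota\le C$. If the end units of a passable colour are not defective, one of its $w_\iota$ is at least one. Thus $\cW\ge K/2$ unless the tube fails.

Let $\cW_\iota$ be the sum of the $w_{\iota'}$ of the other colours, recomputed without the two slots of $\iota$. It depends only on $\cE_\iota$. The recomputation changes $\Xi_0$, $\Xi$ and $Z_{\iota'}$ by at most $C$ times the sum of $J$ between the slots of $\iota$ and those of $\iota'$. For $Z_{\iota'}$ this holds because the mean of a candidate is at most $C(m^s+m^i)$. Hence
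\begin{equation}\label{sens}
|\cW-\cW_\iota|\le C(1+J_\iota).
\end{equation}
We define a measure $\Pi$ as follows. We integrate over $\cE$ with $\bP$ and sum over $\iota$ with weight $w_\iota/\max(\cW_\iota,K/4)$. Then we sample the pair of states from $\pi_\iota$, and all other states from $\bP(\cdot|\cE)$. This gives configurations $X,X'$ with $X\cup s'=X'\cup s$. Put $\Pi_1=F(X)^2\Pi$ and $\Pi_2=F(X')^2\Pi$. By Lemmas \ref{indep} and \ref{coup}, $\Pi|F(X)-F(X')|^2$ is negligible. So are, therefore, $\mathsf h(\Pi_1,\Pi_2)$ and $\Pi_1(\Phi(X)\Phi(X')\le0)$.

\emph{Step 2: marginals.} Under $\Pi_1$, given $\iota$, $\cE_\iota$, $s$ and the states, the density of $s'$ is proportional to $\phi_y$ times a function with values in $[0,1]$. This function equals one outside $\mathcal I$. The marginal of $\Pi_1$ on $\cE$ and the initial states is at most $C\bQ$. By Lemma \ref{adm}, $s'$ is thus independent of $X$ and has density $\phi_y$, up to a negligible total variation.

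To find the law of $X$ we replace $\cW_\iota$ by $\cW$. Where $w_\iota>0$, the conditional mean of $(1+J_\iota)^2$ over the candidates is at most $C/Z_\iota\le C$. By \eqref{sens}, the replacement costs at most $CK^{-2}$ in $\mathsf h$. Let $A_\iota\nu$ be the first marginal of $\pi_\iota$. The density with respect to $\bQ$ is now bounded, and equals $1+\alpha$ unless the tube fails, where
\[ \alpha=\sum_\iota w_\iota(A_\iota-1)/\max(\cW,K/4). \]
Failure is negligible by \eqref{fail}. Under $\bP(\cdot|\cE)$, $\alpha$ is a sum of $K$ independent centred terms of size $O(1/K)$, and different tubes are independent. Let $\bar\alpha$ be the mean of $\alpha$ over a bundle. Hoeffding's inequality gives
\begin{gather*}
\log\bP\exp\Big(cK\sum_{\rm tubes}\alpha^2\Big)\le CL,\qquad\log\bP\exp\Big(cKm\sum_{\rm bundles}\bar\alpha^2\Big)\le CL/m,\\
\log\bP\exp\Big(cK\sum_{\rm tubes}\alpha^2\one(|\alpha|>\rho^{-1/3})\Big)\le CLe^{-c\rho^{1/3}}.
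\end{gather*}
We define $\alpha_y$ by $(1+\alpha_y)^2=1+\bQ\big(\alpha\one(|\alpha|\le\rho^{-1/3})\,\big|\,X\big)$, with $|\alpha_y|\le\rho^{-1/3}$. By \eqref{ent}, it satisfies the last two bounds of Prop.~\ref{tr}. Moreover the $(X,s')$-marginal of $\Pi_1$ is at negligible distance $\mathsf h$ from $(1+\alpha_y)^2\Phi^2\otimes\phi_y$. The same argument for the $(X',s)$-marginal of $\Pi_2$ defines $\alpha_x$.

\emph{Step 3: wave functions.} Let $\Psi_y=\mathsf V_y(1+\alpha_y)\Phi$. Let $\hat G_y$ be defined like $G_y$, with $(1+\alpha_y)\Phi$ in place of $\Phi$. Since $X\cup s'=X'\cup s$, Steps 1 and 2 show that $\mathsf h(\hat G_x,\hat G_y)$ is negligible. We have
\[ 0\le\hat G_y-\Psi_y^2\le2(G_y-|\mathsf V_y\Phi|^2)+2\rho^{-2/3}G_y. \]
As $(\hat G_y^{1/2}-|\Psi_y|)^2\le(\hat G_y-\Psi_y^2)^2/\hat G_y$, this gives $\|\hat G_y^{1/2}-|\Psi_y|\|^2\le C(\Delta_y+\rho^{-4/3})$.

It remains to compare signs. Where $G_y-|\mathsf V_y\Phi|^2\le G_y/2$, the functions $\Psi_y$ and $\mathsf V_y\Phi$ have the same sign. The interpretation of this difference as a variance therefore shows that
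\[ (\Phi^2\otimes\phi_y)\big(\Phi(X)\Psi_y(X\cup s')\le0\big)\le C\Delta_y. \]
The same bounds hold for $x$. If $\Psi_x\Psi_y\le0$, then one of $\Psi_y\Phi(X)$, $\Phi(X)\Phi(X')$ and $\Phi(X')\Psi_x$ is non-positive. Hence this event has $\hat G_y$-measure at most $C(\Delta_x+\Delta_y)$, up to negligible terms. Up to such terms, we conclude that
\[ \|\Psi_x-\Psi_y\|^2\le C(\Delta_x+\Delta_y), \]
with a universal constant. Finally, each position of a bundle occurs in several translates of the family. We average the functions $\alpha_{x_j},\alpha_{y_j}$ over these, which preserves all three bounds by convexity.\qed

\appendix
\section{Analysis of the Trial State}\label{sA}

We prove Prop.~\ref{up} with a Jastrow function. Let $\vartheta:[0,\infty)\to[0,1]$ be smooth and compactly supported, with $\vartheta(0)=1$. Assume that $u(x)=\mu\vartheta(|x|)/4\pi|x|$ has $\hat u\ge0$. Put $\varphi=1-w\vartheta$, and let $\mathbb E$ refer to the density proportional to $\prod_{i<j}\varphi^2(x_i-x_j)$. The functions $u_N=-2\rho\log\varphi\ge0$ converge to $u$ in $L^1\cap L^2$. Define
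\[ \xi=\rho^{-1/2}\sum_i(\delta_{x_i}-L^{-3}),\quad\mathsf v=-u_N*\xi,\quad F=e^{\mathsf v/\sqrt\rho},\quad\mathsf f=\sqrt\rho\,(F/\bar F-1), \]
with $\bar F=\fint F$. We have $F\le C$ and $\bar F\ge1$. Norms and scalar products of these fields refer to $\mathbb E\fint$. Omitting one or two particles changes them by $O(N^{-1/2})$, which is harmless below.

Given the other particles, $x_1$ has density proportional to $F$. Therefore
\[ \mathsf P(h):=N^{-1}\mathbb E\sum_{i\ne j}\Big(h(x_i-x_j)-\fint h\Big)=\<\mathsf f,h*\xi\>. \]
Applying this to the autocorrelation of $h$ gives $\|h*\xi\|\le C(\|h\|_2+\|h\|_1\|\mathsf f\|)$. Since $\mathsf f$ is a non-decreasing Lipschitz function of $\mathsf v$ and both have mean zero,
\[ c\|\mathsf f\|^2\le\<\mathsf f,\mathsf v\>=-\mathsf P(u_N). \]
For small $t$, the difference $u_N-p_t*u$ is small in $L^1\cap L^2$, while $\mathsf P(p_t*u)\ge-C_t$. Hence $\|\mathsf f\|$ and $\|\mathsf v\|$ are bounded, and $\mathsf f-\mathsf v\to0$ in $L^1$.

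Along a subsequence, $\xi$ converges in law to a stationary field. Conditioning on all particles but one gives, for test functions $h,h'$,
\[ \mathbb E\big[\xi(h)e^{i\xi(h')}\big]=\mathbb E\big[\big(\mathsf f(h)+i\textstyle\int hh'\big)e^{i\xi(h')}\big]+o(1). \]
We pass to the limit and differentiate at $h'=0$. This shows that the limiting field has spectral density $1/(1+\hat u)$. Thus the limit of $\mathsf v$ has a covariance $\Gamma$ with $\hat\Gamma=\hat u^2/(1+\hat u)$. Fatou's lemma for $\mathsf P(p_t*u)$, followed by $t\to0$, gives $\limsup\<\mathsf f,\mathsf v\>\le\Gamma(0)$. But $\<\mathsf f,\mathsf v\>$ is the mean of $\sqrt\rho(F-1)\mathsf v/\bar F\ge c\rho(F-1)^2$, whose limit in law has mean $\Gamma(0)$. So $\mathsf f^2$ is uniformly integrable, and $\mathbb E\,\mathsf f(0)\mathsf f(x)\to\Gamma(x)$.

Conditioning on all particles but two, the pair density is $\rho^2\varphi^2(x)\big(1+\rho^{-1}\mathbb E\,\mathsf f(0)\mathsf f(x)+O(1/N)\big)$. An integration by parts (the Jackson-Feenberg identity) gives
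\[ \frac E{L^3}\le\frac{\rho^2}2\int(m_1+m_2)(x)\big(1+\rho^{-1}\mathbb E\,\mathsf f(0)\mathsf f(x)\big)dx+o(1), \]
where $m_1=|\nabla\varphi|^2+\frac12v\varphi^2\ge0$ and $m_2=\varphi(-\Delta+\frac12v)\varphi$. Let $\sigma=\mu/8\pi|x|-u/2$. Writing $\varphi=f+w(1-\vartheta)$ and using the scattering equation, we find
\[ \int m_1=\int m_2=4\pi\fa+\rho^{-2}\big(\|\nabla\sigma\|_2^2+o(1)\big),\qquad\rho m_2\to-\Delta\sigma\ \text{ in }L^1. \]
In the term with $m_1$ we use $\mathbb E\,\mathsf f(0)\mathsf f(x)\le\|\mathsf f\|^2$. Consequently,
\begin{equation}\label{fun}
\limsup\frac{E-4\pi\fa\rho N}{L^3}\le\int\Big[\frac{(\mu-k^2\hat u)^2}{4k^2}+\frac{(2\mu-k^2\hat u)\hat u^2}{4(1+\hat u)}\Big]\dk.
\end{equation}
The integrand equals $e(k)$ for
\[ \hat u_0=\frac1{s(k)}-1=\frac1\pi\int_0^{2\mu}\sqrt{\frac{2\mu-t}t}\,\frac{dt}{k^2+t}. \]
This is a mixture of Yukawa potentials of total weight $\mu$. So $u_0$ satisfies all our assumptions except compact support, and it decays like $|x|^{-2}$. We take $u=u_0\chi(\delta\cdot)$, with a smooth, radial, positive definite cutoff $\chi\ge0$, $\chi(0)=1$. As $\delta\to0$, $u-u_0\to0$ in $H^1$, and the right side of \eqref{fun} tends to $\int e\dk$.\qed

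\end{document}
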